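\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ts}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\asinh}{arcsinh}
\allowdisplaybreaks

\title{Solving Sparse Linear Programs in Almost Quadratic Time\\ using Randomized Linear Algebra}
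\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large linear programs (LPs) are usually sparse. Nevertheless, for a general LP with $n$ variables, $\Theta(n)$ constraints and $O(n)$ non-zero entries, the best known running time for a high-accuracy solution is the same as for a dense one, and is at least the time $n^{\omega}$ of matrix multiplication. We give a randomized algorithm that solves an LP with $m\le n$ constraints in $O(n^{\delta}\sqrt{mn}\,(\nnz(A)+n))$ bit operations, for every fixed $\delta>0$, up to a factor polynomial in the number of bits of the entries, of the size of a solution and of the accuracy. For sparse LPs this is $n^{2+\delta}$, which matches the best known exponent for a single sparse linear system. No fast matrix multiplication is used. The algorithm has two parts. The first is a linear solver, based on sketching, $2$-adic lifting and lattice reduction, that preprocesses an $m\times m$ matrix with about $m$ matrix-vector products and then handles each right-hand side with about $\sqrt m$ products. The second is a long-step Interior Point Method that reduces the duality gap by a constant factor using about $\sqrt n$ solves with one fixed matrix.
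\end{abstract}

\section{Introduction}\label{sec:intro}

Linear programming is a basic primitive of optimization, and the instances that arise in network design, planning and machine learning typically have few non-zero entries per variable. It is natural to ask whether sparsity alone, with no assumption on the pattern of the non-zeros or on conditioning, makes an LP easier to solve. We work with the primal problem
\begin{equation}\label{eq:primal}
\min\ c^\ts x,\quad\text{subject to } Ax=b,\ x\ge 0,
\end{equation}
where $A$ is an $m\times n$ matrix with $m\le n$, and with its dual
\begin{equation}\label{eq:dual}
\max\ b^\ts y,\quad\text{subject to } A^\ts y+s=c,\ s\ge 0.
\end{equation}
Throughout, $N=\nnz(A)+n$ is the size of the input. Interior Point Methods (IPMs)~\cite{Kar84,Wri97} reduce these problems to a sequence of \emph{normal equations}
\begin{equation}\label{eq:normal}
AD^2A^\ts\,\Delta y=f,
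\end{equation}
where the diagonal matrix $D$, with $D_{ii}^2=x_i/s_i$, changes from one iteration to the next.

Chowdhury, London, Avron and Drineas~\cite{CLAD20} describe the two obstacles to solving these systems quickly. Direct solvers cannot exploit irregular sparsity, and iterative solvers, which can, suffer from the ill-conditioning of $AD^2A^\ts$. They overcome both when $m\ll n$, using Randomized Linear Algebra (RLA) to build a preconditioner and to correct the error of the solver. Their preconditioner is a dense $m\times m$ matrix. So is the inverse maintained by the theoretically fastest IPMs. Once $m$ is comparable to $n$, these matrices dominate the cost and the benefit of sparsity disappears. One can avoid them by solving each system from scratch with about $m$ sparse matrix-vector products, but over $\sqrt n$ iterations this takes time $n^{2.5}$, which is worse than the dense bound.

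In this paper we show that, when $m=\Theta(n)$, the whole LP can be solved in essentially the time $mN$ that is needed for \emph{one} system of the form~\eqref{eq:normal}. The bound counts bit operations. Section~\ref{sec:ext} extends it to a range of short-and-fat matrices.

\subsection{Our contributions}\label{sec:contrib}

Our first contribution is a solver for many right-hand sides that arrive one at a time (Theorem~\ref{thm:solver}). Given an $m\times m$ matrix that can be applied in time $\Ot(N)$, it uses
\begin{equation}\label{eq:costs}
\Ot(mN+m^{2+\delta})\ \text{ bit operations once, and }\ \Ot(\sqrt m\,N)\ \text{ for each right-hand side.}
\end{equation}
Following Kelner~\cite{Kel26}, we scale and perturb the matrix to an integer matrix $M$ that equals the identity modulo $2$. Then $M^{-1}f$ can be computed modulo $2^t$ with $t$ matrix-vector products. The rational solution has about $m$ bits per entry, so recovering it takes $t\approx m$. We instead add a negligible \emph{correction vector} to the scaled right-hand side, chosen so that the exact solution becomes an \emph{integer} vector with about $\sqrt m$ bits per entry. We prove that such a correction lies in the span of a sketching matrix with about $\sqrt m$ columns, and we find it by solving an approximate closest vector problem in a lattice of that dimension.

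Our second contribution is an IPM that can take advantage of this solver (Theorem~\ref{thm:phase}). It takes long steps in a wide neighborhood, and each step reduces the duality measure by a constant factor. During such a step a constant fraction of the entries of $D$ may change by a constant factor, and a standard method must update its matrix for all of them. We update an entry only when the corresponding variable has grown by a factor of about $\sqrt n$. The resulting loss in conditioning is absorbed by a nested proximal method. One long step then needs only $\Ot(n^{1/2+\delta})$ solves with the matrix $AD^2A^\ts$ of its starting point.

Together, the two components give our main result.

\begin{theorem}\label{thm:main}
Fix $\delta>0$. Let $A,b,c$ be integral and let $L\ge\log_2(2n)$ be a given integer. Assume that all entries of $A,b,c$, and of some optimal solution $x^*$ of eqn.~\eqref{eq:primal}, are at most $2^L$ in absolute value. Then, with probability at least $1-2^{-L}$, Algorithm~\ref{alg:ipm} yields a vector $x\ge0$ with
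\[
c^\ts x\le c^\ts x^*+2^{-L}\qquad\text{and}\qquad \|Ax-b\|_1\le 2^{-L}.
\]
It uses $O\big(n^{\delta}\sqrt{mn}\;N\cdot L^{O(1)}\big)$ bit operations, where the exponent of $L$ is an absolute constant.
\end{theorem}

In particular, an LP with $\Ot(n)$ non-zeros, and with polynomially bounded entries and solution, is solved to inverse-polynomial accuracy in $O(n^{2+\delta})$ bit operations. No assumption is made on the rank or the condition number of $A$, and no feasible starting point is required. A linear system is a special case of an LP, so an exponent below $2$ would also improve the best known bound for sparse, polynomially conditioned linear systems~\cite{Kel26}.

\subsection{Comparison with Related Work}\label{sec:related}

The IPM of~\cite{CLAD20} takes $\Ot(n^2)$ iterations of cost $\Ot(N+m^3)$. Its successors reduce the iteration count to $\Ot(n)$~\cite{CDLAD22} and $\Ot(\sqrt n)$~\cite{DCAD22}. In the Theoretical Computer Science literature, general LPs are solved with $\Ot(\sqrt m\,(N+m^2))$~\cite{LS15} or $\Ot(mn+m^{2.5})$~\cite{BLL21} operations, and with $(n^{\omega}+n^{2.5-\alpha/2}+n^{2+1/18})\,n^{o(1)}$ operations~\cite{CLS19,JSWZ21}. Here $\omega$ and $\alpha$ are the exponent and the dual exponent of matrix multiplication, and the best current bound is $\omega\le 9/4$~\cite{OAI26}. For $m=\Theta(n)$, Theorem~\ref{thm:main} improves on all of these whenever $N\le n^{5/4-\Omega(1)}$. For $N=\Ot(n)$ it would still do so if $\omega=2$. It gives no improvement for dense matrices. Faster algorithms are known for special sparsity patterns, such as small treewidth~\cite{DLY21}.

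Peng and Vempala~\cite{PV21} were the first to solve sparse linear systems faster than matrix multiplication in the bit model; see also~\cite{Nie22}. Ghadiri, Peng and Vempala~\cite{GPV23} carried this over to $p$-norm regression, but their bound for sparse LPs is below $n^\omega$ only if $\omega>2.5$. Kelner~\cite{Kel26} recently solved a single system in $\Ot(mN)$ bit operations by making the modular step of Dixon's lifting~\cite{Dix82} trivial. His idea is the starting point of Section~\ref{sec:solver}. Over a finite field, a trade-off like eqn.~\eqref{eq:costs} follows from the block projections of Eberly et al.~\cite{EGGSV07}. Our solver is an analogue for approximate real solutions, in which lattice reduction replaces block Hankel algebra.

The lattice reduction in Appendix~\ref{app:lattice} follows the recursive, overlapping-block scheme of~\cite{KS01,NS16,KEF21,RH23}, and its analysis is in the spirit of~\cite{HPS11}. We need a running time that is almost cubic in the dimension, together with a guarantee on all Gram--Schmidt norms. The bound of~\cite{NS16} is quartic and the faster bounds of~\cite{KEF21,RH23} are heuristic, so we prove the version that we use.

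Our IPM uses Bregman proximal steps~\cite{Eck93} for the hyperbolic entropy of~\cite{GHS20}, nested regularization as in~\cite{AZ18}, the quadratic extension of~\cite{BCLL18}, and lazy rank-one updates as in~\cite{Kar84}. The idea of regularizing towards earlier iterates at several time scales, in order to bound the movement of the iterates and hence the number of low-rank updates, appears in the work of Karmarkar, O'Carroll and Sidford on matrix games~\cite{KOS26}.

\section{Notation and Background}\label{sec:background}

We write $\|\cdot\|$ for the Euclidean and the spectral norm, $\one$ for the all-ones vector, and $e(t)=e^{2\pi i t}$. Scalar functions act on vectors entry by entry. A \emph{dyadic} number is an integer divided by a power of two. The parameter $\delta\in(0,1/2]$ is fixed, and $r=\lceil1/\delta\rceil$. Constants in $O(\cdot)$ may depend on $\delta$. The notation $\Ot(\cdot)$ also hides a fixed power of $L$, and a power of $\log(nL)$ that may depend on $\delta$. In Section~\ref{sec:solver} read $m$ for $n$ in this convention.

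We use fast integer and polynomial multiplication. Thus arithmetic on $t$-bit numbers costs $t\,\mathrm{polylog}(t)$ bit operations, and a Toeplitz matrix can be applied in nearly linear time. We also use two published results.
\begin{itemize}
\item[(F1)] Given a basis of a two-dimensional lattice with $t$-bit entries, a unimodular transformation to a basis that starts with a shortest non-zero vector can be found in $t\,\mathrm{polylog}(t)$ bit operations~\cite{Sch91}.
\item[(F2)] Householder triangularization of a $d\times d$ matrix $X$ with $t$-bit floating-point numbers takes $O(d^3)$ arithmetic operations. Its output is upper triangular and equals $U(X+E)$, where $U$ is orthogonal and $\|E\|\le d^{O(1)}2^{-t}\|X\|$, provided $t$ exceeds a constant multiple of $\log d$~\cite[Theorem 19.4]{Hig02}.
\end{itemize}
Finally, we recall the lifting procedure.

\begin{lemma}[\cite{Dix82,Kel26}]\label{lem:lift}
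Let $M\equiv I\pmod 2$ be an $m\times m$ integer matrix and let $y\in\Z^m$ be given modulo $2^t$. Then $M^{-1}y\bmod 2^t$ can be computed with $t$ products of $M$ with $0/1$ vectors and $O(mt)$ additions of integers of magnitude $O(m\|M\|)$.
\end{lemma}
\begin{proof}
Write $y\equiv\sum_{j<t}2^jy_j$ with $y_j\in\{0,1\}^m$. Set $r_0=0$, $z_j=(r_j+y_j)\bmod2$ and $r_{j+1}=(r_j+y_j-Mz_j)/2$. The division is exact, $\|r_j\|_\infty\le1+m\|M\|$ by induction, and $M\sum_{j<t}2^jz_j\equiv y\pmod{2^t}$.
\end{proof}

\section{The Sketch-and-Lift Solver}\label{sec:solver}

In this section we establish the costs in eqn.~\eqref{eq:costs}.

\begin{theorem}\label{thm:solver}
Let $L\ge\log_2(2m)$ and let $B\in\Z^{m\times m}$ satisfy $\|B\|,\|B^{-1}\|\le2^L$. Suppose that $B$ can be applied to a $0/1$ vector in $\Ot(N)$ bit operations, where $N\ge m$. The preprocessing of Algorithm~\ref{alg:solver} takes $\Ot(mN+m^{2+\delta})$ bit operations. With probability at least $1-2^{-L}$, the following then holds for all $f\in\Z^m$ with $\|f\|\le2^L$ simultaneously: the query takes $\Ot(\sqrt m\,N)$ bit operations and returns a vector within distance $2^{-L}$ of $B^{-1}f$.
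\end{theorem}

We may assume that $L$ is an integer exceeding a large constant. Put $\ell=11L$. The \emph{sketching dimension} is $k=g^r$, where $g$ is the least even integer with $g^r\ge2\sqrt m\,\ell$. Thus $k=O(\sqrt m\,L)$.

\medskip\noindent\textbf{Construction of $M$.}
Let $Z$ be the power of two in $[16m^2,32m^2)$. Let $T$ be a Toeplitz matrix and $\Delta$ a diagonal matrix whose defining entries are independent and uniform in $\{0,\dots,Z-1\}$. Set
\begin{equation}\label{eq:M}
M=2^{9L+1}B+I+2T+2\Delta .
\end{equation}
Then $M\equiv I\pmod2$ and $\|I+2T+2\Delta\|\le2^{4L}$. Consequently,
\begin{equation}\label{eq:Mbounds}
\|M\|\le2^\ell,\qquad\|M^{-1}\|\le1,\qquad\|2^{9L+1}M^{-1}-B^{-1}\|\le2^{1-3L}.
\end{equation}
The group $G=\Z^m/M\Z^m$ has odd order $|\det M|\le2^{m\ell}\le 2^{k^2/4}$. The matrices $T$ and $\Delta$ ensure that it has few generators.

\begin{lemma}\label{lem:rank}
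With probability $1-O(2^{-k/2})$, the group $G$ is a product of at most $k/2$ cyclic groups.
\end{lemma}
\begin{proof}
Let $h=k/2$. By the Smith normal form, it suffices to show that $M$ has corank less than $h$ modulo every prime $p$. If the corank is at least $h$, then $p^h$ divides $\det M$. So we need only consider odd primes $p\le2^h$.

Let $p\le8m$ and fix $\Delta$. A uniformly random Toeplitz matrix over $\mathbb F_p$ maps each non-zero vector to a uniformly random vector. The law of $T\bmod p$ has density at most $(1+p/Z)^{2m-1}\le3$ with respect to the uniform law. Hence the expected number of non-zero kernel vectors of $M\bmod p$ is at most $3$, and the corank is at least $h$ with probability at most $3/(p^h-1)$. These probabilities sum to $O(2^{-h})$.

Let $p>8m$ and fix $T$. Reveal the entries of $\Delta$ in order, and follow the corank of the leading principal submatrices of $M\bmod p$. At each step it grows by at most one. It grows only if the new row and column leave the rank unchanged, which happens for at most one value of the new diagonal entry modulo $p$. This has conditional probability at most $1/p+1/Z\le1/(4m)$. So the final corank is at least $h$ with probability at most $\binom mh(4m)^{-h}\le4^{-h}$. A union bound over at most $2^h$ primes concludes the proof.
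\end{proof}

\noindent\textbf{Construction of $W$.}
Let $\eta=2^{-\ell}/m$ and let $Z'$ be the least power of two with $Z'\ge2/\eta$. For $j=0,\dots,\lfloor\log_2m\rfloor$, draw a list $\mathcal C_j$ of $C2^j\ell$ independent vectors in $\Z^m$, where $C$ is a large constant. Each entry of such a vector is, independently, uniform in $\{0,\dots,Z'-1\}$ with probability $2^{-j}$, and zero otherwise. A \emph{sample} is a uniformly random member of $\mathcal C_j$ for a uniformly random $j$. The sketching matrix $W\in\Z^{m\times k}$ has independent columns, each of which is the sum of $\lceil8k(1+\log_2m)\rceil$ independent samples.

By a Chernoff bound, the lists have $O(m\ell\log(2m))$ non-zero entries in total, except with probability $2^{-\ell}$. So $W$ is a product of two matrices with $\Ot(m)$ non-zeros each, and both $W$ and $W^\ts$ can be applied with $\Ot(m)$ arithmetic operations. The next lemma says that every vector can be moved into $M\Z^m$ by a small correction in the span of $W$. Its proof adapts the second moment argument of Erd\H{o}s and R\'enyi~\cite{ER65}.

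\begin{lemma}\label{lem:generate}
With probability $1-O(2^{-\ell})$, every $y\in\Z^m$ can be written as
\begin{equation}\label{eq:generate}
y=Wa+Mz,\qquad a\in\Z^k,\quad z\in\Z^m,\quad\|a\|_\infty\le4^k,
\end{equation}
and the same is true with $M^\ts$ in place of $M$.
\end{lemma}
\begin{proof}
Condition on the event of Lemma~\ref{lem:rank}. Since $M$ and $M^\ts$ have the same norm and Smith form, it suffices to treat $M$. The characters of $G$ are the maps $y\mapsto e(\theta^\ts y)$ with $\theta\in M^{-\ts}\Z^m/\Z^m$, and they form a group isomorphic to $G$. We represent $\theta$ in $[-\frac12,\frac12)^m$. If $\theta\ne0$, then $M^\ts\theta$ is a non-zero integer vector, so $\|\theta\|_\infty\ge\eta$.

\emph{The columns have small bias.} Call an entry of $\theta$ large if its absolute value is at least $\eta/2$. A character is determined by the positions of its large entries and by the intervals of a grid of width $\eta/2$ that contain them. Indeed, two characters that share these data differ by less than $\eta$ in every entry. So there are $2^{O(2^j\ell)}$ characters whose number of large entries lies in $[2^j,2^{j+1})$. Fix one of them. If $\theta_i$ is large and $t$ is uniform in $\{0,\dots,Z'-1\}$, then $|\Ex\,e(t\theta_i)|\le1/(2Z'|\theta_i|)\le1/2$. Therefore a vector $u$ drawn for $\mathcal C_j$ satisfies
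\[
|\Ex\,e(\theta^\ts u)|\le(1-2^{-j-1})^{2^j}\le e^{-1/2}.
\]
By Hoeffding's inequality and a union bound, except with probability $2^{-\ell}$, every $\theta\neq0$ has a list $\mathcal C_j$ on which the average of $e(\theta^\ts u)$ has modulus at most $3/4$. Fix such lists. A sample $u$ then has $|\Ex\,e(\theta^\ts u)|\le1-1/(4+4\log_2m)$, and a column $w$ of $W$ has
\begin{equation}\label{eq:bias}
|\Ex\,e(\theta^\ts w)|\le4^{-k}\qquad\text{for all }\theta\ne0.
\end{equation}

\emph{Small combinations cover $G$.} Let $a$ be uniform in $\{0,\dots,4^k-1\}^k$, and let $\pi$ be the law of $Wa$ in $G$, for fixed $W$. Let $\theta$ have order $q\ge2$. If $t,t'$ are independent and uniform in $\{0,\dots,4^k-1\}$, then $(t-t')\theta=0$ with probability at most $1/q+4^{-k}$. By eqn.~\eqref{eq:bias} and the independence of the columns,
\[
\Ex_W|\hat\pi(\theta)|^2=\Big(\Ex\,e\big((t-t')\theta^\ts w\big)\Big)^k\le\Big(\frac1q+2\cdot4^{-k}\Big)^k\le3\min\{q,2^k\}^{-k}.
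\]
By Lemma~\ref{lem:rank}, at most $q^{k/2}$ characters have order $q$. Hence
\[
\Ex_W\sum_{\theta\ne0}|\hat\pi(\theta)|^2\le3\sum_{q\ge2}q^{-k/2}+3|G|2^{-k^2}=O(2^{-k/2}).
\]
So, with probability $1-O(2^{-k/2})$, Parseval's identity gives $\sum_{y\in G}\pi(y)^2<2/|G|$. The support of $\pi$ then contains more than half of $G$, and every element of $G$ is a difference of two elements of the support. This is eqn.~\eqref{eq:generate}.
\end{proof}

\noindent\textbf{Finding the correction.}
We call an upper triangular matrix $R$ with positive diagonal \emph{size-reduced} if $|R_{ij}|\le R_{ii}/2$ for all $j>i$. The following lemma is proved in Appendix~\ref{app:lattice}.

\begin{lemma}\label{lem:cvp}
Let $d=2g^r$ and $\beta\ge d$. There is an explicit number $\gamma$, independent of $\beta$, with $\log\gamma=O(d\log^rd)$ and the following property. A size-reduced $d\times d$ integer matrix $R$ with diagonal entries at most $2^\beta$ can be preprocessed deterministically in $g^2d^3\beta\,\mathrm{polylog}(\beta)$ bit operations. Afterwards, given a dyadic vector $\xi$ with $O(\beta)$-bit entries, we can find in $d^2\beta\,\mathrm{polylog}(\beta)$ bit operations a vector of $R(\xi+\Z^d)$ that is at most $\gamma$ times longer than the shortest one.
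\end{lemma}

We take $d=2k$. Let $\Gamma$ be the least power of two that is at least $\gamma$, $2^\ell$, $mk4^k$ and $mk\max_{ij}|W_{ij}|$. Then $\|W\|\le\Gamma$ and $\log\Gamma=\Ot(\sqrt m)$. Set $Q=\Gamma^6$ and $P=\Gamma^{13}$. Residues modulo $P$ are taken in $(-P/2,P/2]$.

\begin{algorithm}[H]
\caption{Sketch-and-lift solver}\label{alg:solver}
\begin{algorithmic}
\State \textbf{Preprocessing}, given $B$:
\State 1. Draw $M$ and $W$. Compute $F=W^\ts M^{-1}W\bmod P$ using Lemma~\ref{lem:lift}.
\State 2. Preprocess $R=\left(\begin{smallmatrix}PI_k&-F\\0&QI_k\end{smallmatrix}\right)$ using Lemma~\ref{lem:cvp}.
\vspace{1mm}
\State \textbf{Query}, given $f$:
\State 3. Compute $t=W^\ts M^{-1}(Qf)\bmod P$ using Lemma~\ref{lem:lift}.
\State 4. Apply Lemma~\ref{lem:cvp} with $\xi=(t/P,0)$, and write the result as $(u,Qa)$ with $u,a\in\Z^k$.
\State 5. Compute $z=M^{-1}(Qf-Wa)\bmod P$ using Lemma~\ref{lem:lift}.
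\State \textbf{Output:} $2^{9L+1}z/Q$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:exact}
If the conclusion of Lemma~\ref{lem:generate} holds, then $Mz=Qf-Wa$ over the integers, and $\|Wa\|\le Q/\Gamma$.
\end{lemma}
\begin{proof}
The set $R(\xi+\Z^{2k})$ consists of the vectors $(u,Qa)$ with $u,a\in\Z^k$ and $u+Fa\equiv t\pmod P$. Write $Qf=Wa_0+Mz_0$ as in eqn.~\eqref{eq:generate}. Then $\|a_0\|\le\Gamma$, and $\|z_0\|\le2Q\Gamma$ because $\|M^{-1}\|\le1$. The vector $(W^\ts z_0,Qa_0)$ belongs to the set and has norm at most $Q\Gamma^3$. As $\gamma\le\Gamma$, Step 4 returns $\|u\|\le\Gamma^{10}$ and $\|a\|\le\Gamma^4$. In particular, $\|Wa\|\le\Gamma^5=Q/\Gamma$.

Next, apply eqn.~\eqref{eq:generate} for $M^\ts$ to each unit vector, and transpose. This gives integer matrices $X$ and $Y$ with
\[
I=XW^\ts+YM,\qquad\|X\|\le\Gamma,\qquad\|Y\|=\|(I-XW^\ts)M^{-1}\|\le2\Gamma^2.
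\]
Let $y=Qf-Wa$, so that $\|y\|\le2\Gamma^7$. Modulo $P$ we have $Mz\equiv y$ and $W^\ts z\equiv t-Fa\equiv u$. Hence $z\equiv Xu+Yy$. The right-hand side has norm at most $2\Gamma^{11}<P/2$, so it equals $z$. Now $Mz-y$ is divisible by $P$ and has norm at most $2\Gamma^{12}+2\Gamma^7<P$. It is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
By Lemma~\ref{lem:exact}, the output equals $2^{9L+1}M^{-1}(f-Wa/Q)$. By eqn.~\eqref{eq:Mbounds}, its distance from $B^{-1}f$ is at most $2^{1-2L}+2^{L+1}/\Gamma\le2^{-L}$.

Let $\beta=\log_2P=\Ot(\sqrt m)$. Each use of Lemma~\ref{lem:lift} costs $\Ot(\beta N)$, and each product with $W$ or $W^\ts$ costs $\Ot(\beta m)$. So Step 1 costs $\Ot(k\beta N)=\Ot(mN)$, and Step 2 costs $\Ot(g^2k^3\beta)=\Ot(m^{2+\delta})$. A query costs $\Ot(\beta N+k^2\beta)=\Ot(\sqrt m\,N)$.
\end{proof}

\section{The Long-Step IPM algorithm}\label{sec:ipm}

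We assume that $n$ exceeds a constant depending on $\delta$; this can be arranged by adding zero columns to the input. The iterates lie in the wide neighborhood
\[
\cN(\mu)=\big\{(x,y,s):\ Ax=b,\ \ A^\ts y+s=c,\ \ x,s>0,\ \ x_is_i\ge\mu\text{ for all }i,\ \ x^\ts s\le4n\mu\big\}.
\]
We describe one step, from a point $(x^\circ,y^\circ,s^\circ)\in\cN(\mu)$ to a point of $\cN(0.55\mu)$.

\medskip\noindent\textbf{Scaling.}
Let $D_{ii}^2=x_i^\circ/s_i^\circ$, and replace $x$ by $\mu^{-1/2}D^{-1}x$ and $s$ by $\mu^{-1/2}Ds$. Both $x^\circ$ and $s^\circ$ become one vector $v$, with $v\ge\one$ and $\|v\|^2\le4n$. With $\cK=\ker(AD)$, the equality constraints read $x\in v+\cK$ and $s\in v+\cK^\perp$. For any such pair,
\begin{equation}\label{eq:orth}
x^\ts s=v^\ts(x+s)-\|v\|^2.
\end{equation}
For $z=(x,\sigma)$ with $x\in v+\cK$ and $\sigma>0$, define
\[
\cT(z)=\Big\{\Big(s-\sigma,\ x-\frac1{4\sigma}\Big):\ s\in v+\cK^\perp\Big\}.
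\]
The operator $\cT$ is monotone: if $\tau\in\cT(z)$ and $\tau'\in\cT(z')$, then
$(\tau-\tau')^\ts(z-z')=\sum_i(\sigma_i-\sigma_i')^2/(4\sigma_i\sigma_i')\ge0$.
Its zero $z^c$ is the point of the central path at which all products equal $1/4$. This point exists because the LP is strictly feasible~\cite{Wri97}.

\medskip\noindent\textbf{Regularization.}
Set
\[
K=\sqrt n,\qquad\Lambda=3\ln n,\qquad\psi(t)=\asinh(t/K),\qquad\br t=\sqrt{K^2+t^2}=K\cosh\psi(t).
\]
Then $\psi'(t)=1/\br t$, and $|\psi(t)|\le\Lambda$ for $|t|\le n^3$. Let $h(t)=\int_0^t\psi$, and $h(z)=\sum_ih(z_i)$ for a vector $z$. For $\lambda>0$ and $p\in\R^{2n}$, let $z(\lambda,p)$ be the solution of
\begin{equation}\label{eq:reg}
0\in\cT(z)+\lambda\big(\psi(z)-p\big).
\end{equation}
To see that it exists and is unique, note that the last $n$ equations,
\begin{equation}\label{eq:sigma}
x_i-\frac1{4\sigma_i}+\lambda\big(\psi(\sigma_i)-p_{n+i}\big)=0,
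\end{equation}
define decreasing functions $\sigma_i(x_i)$ from $\R$ onto $(0,\infty)$. The first $n$ equations then say that
\begin{equation}\label{eq:grad}
\big(\phi_i(x_i)\big)_{i\le n}\in\cK^\perp,\qquad\text{where}\quad\phi_i(t)=v_i-\sigma_i(t)+\lambda\big(\psi(t)-p_i\big).
\end{equation}
Each $\phi_i$ increases strictly from $-\infty$ to $\infty$. So eqn.~\eqref{eq:grad} is the optimality condition for a strictly convex, coercive function on $v+\cK$.

Our target is $z^*=z(\lambda_0,0)$ with $\lambda_0=1/(100\Lambda)$. Moving halfway towards it gives the desired step.

\begin{lemma}\label{lem:step}
We have $\|z^*\|_\infty\le5n$ and $h(z^*)\le5n\Lambda$. Write $z^*=(x,\sigma)$ and $s=\sigma-\lambda_0\psi(x)$. Then $x^+=(v+x)/2\in v+\cK$ and $s^+=(v+s)/2\in v+\cK^\perp$ satisfy
\[
x_i^+,s_i^+\ge0.49,\qquad x_i^+s_i^+\ge0.555,\qquad(x^+)^\ts s^+\le2.15\,n.
\]
\end{lemma}
\begin{proof}
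By eqn.~\eqref{eq:orth} and $v\ge\one$, we have $\|z^c\|_1\le\|v\|^2+n/4\le5n$. Monotonicity gives $\psi(z^*)^\ts(z^c-z^*)\ge0$, so $h(z^*)\le h(z^c)$ by convexity. The scalar function $h$ is even, and is increasing and superadditive on $[0,\infty)$. Hence $h(z^*)\le h(5n)\le5n\Lambda$, which proves the first two claims.

By eqn.~\eqref{eq:reg}, $s\in v+\cK^\perp$. Let $\hat x=1/(4\sigma)$ and $\eta=0.01$. Since $\lambda_0\|\psi(z^*)\|_\infty\le\eta$, we have $\|x-\hat x\|_\infty\le\eta$ and $\|s-\sigma\|_\infty\le\eta$. Thus $2x_i^+\ge0.99+\hat x_i$ and $2s_i^+\ge0.99+\sigma_i$. The Cauchy--Schwarz inequality gives $4x_i^+s_i^+\ge(0.99+0.5)^2\geq 4\cdot0.555$.

Finally, let $S=v^\ts(x+s)$. Since $v^\ts\one\le2n$, we have $\one^\ts(\hat x+\sigma)\le v^\ts(\hat x+\sigma)\le S+4\eta n$. By eqn.~\eqref{eq:orth},
\[
S=\|v\|^2+x^\ts s\le4n+\sum_i(\hat x_i+\eta)(\sigma_i+\eta)\le4.25\,n+\eta S+5\eta^2n.
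\]
So $S\le4.3\,n$, and eqn.~\eqref{eq:orth} gives $(x^+)^\ts s^+=S/2$.
\end{proof}

\noindent\textbf{The local solver.}
We reach $z^*$ through a sequence of problems with the much larger weight $\lambda=K$. Write $Z(p)=z(K,p)$. The next lemma explains this choice. The curvature of such a problem is nearly the same in all coordinates, except those in which $x_i$ or $\sigma_i$ is larger than $K$.

\begin{lemma}\label{lem:curv}
Let $\lambda=K$ and $\|p\|_\infty\le\Lambda$. If $\sigma=\sigma_i(t)\le n^3$, then
\[
\frac12\cdot\frac{\br\sigma}{\br t}\le\phi_i'(t)\le6\Lambda\cdot\frac{\br\sigma}{\br t}.
\]
\end{lemma}
\begin{proof}
Differentiating eqns.~\eqref{eq:sigma} and~\eqref{eq:grad} gives
\begin{equation}\label{eq:deriv}
\phi_i'(t)=\frac K{\br t}+|\sigma_i'(t)|,\qquad|\sigma_i'(t)|=\Big(\frac1{4\sigma^2}+\frac K{\br\sigma}\Big)^{-1}.
\end{equation}
If $\sigma\le K$, the first term proves the lower bound. If $\sigma>K$, then $1/(4\sigma^2)\le K/\br\sigma$, so $|\sigma_i'(t)|\ge\br\sigma/(2K)\ge\br\sigma/(2\br t)$.

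For the upper bound, the first term is at most $\br\sigma/\br t$. If $|t|\le4K\Lambda$, then $|\sigma_i'(t)|\le\br\sigma/K\le5\Lambda\br\sigma/\br t$. Otherwise, since $|t-1/(4\sigma)|\le2K\Lambda$ by eqn.~\eqref{eq:sigma}, we have $t>0$ and $\sigma\le1/(2t)$. Then $|\sigma_i'(t)|\le4\sigma^2\le t^{-2}\le\br\sigma/\br t$.
\end{proof}

The algorithm keeps a lazily updated \emph{reference point} $\bar z=(\bar x,\bar\sigma)$ and the diagonal matrix $\Omega$ with $\Omega_{ii}=\br{\bar\sigma_i}/\br{\bar x_i}$. The projection onto $v+\cK$ in the $\Omega$-norm is
\begin{equation}\label{eq:proj}
\Pi_\Omega(x)=x-\Omega^{-1}DA^\ts\big(AD^2\Omega^{-1}A^\ts\big)^{-1}AD(x-v).
\end{equation}
Define the tolerances $\xi_j=n^{-20\cdot3^j}$ for $j=0,\dots,r$.

\begin{lemma}\label{lem:local}
Let $\|p\|_\infty\le\Lambda$ and $\|\bar z\|_\infty\le n^{5/2}$. There is a procedure \textsc{Local}$(p)$ that either fails or returns a point within distance $\xi_r$ of $Z(p)$. It does not fail if $\|\psi(Z(p))-\psi(\bar z)\|_\infty\le2$. It uses $O(\log^2n)$ evaluations of $\Pi_\Omega$ to accuracy $n^{-O(1)}$, and $\Ot(n)$ further bit operations.
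\end{lemma}
\begin{proof}
Let $I_i(a)$ be the interval of all $t$ with $|\psi(t)-\psi(\bar x_i)|\le a$ and $|\psi(\sigma_i(t))-\psi(\bar\sigma_i)|\le a$. Find by bisection an interval $I_i$ with $I_i(5/2)\subseteq I_i\subseteq I_i(3)$, and fail if it is empty. On $I_i$, the numbers $\br t$ and $\br{\sigma_i(t)}$ are within a factor $e^3$ of $\br{\bar x_i}$ and $\br{\bar\sigma_i}$. Let $\tilde\phi_i$ agree with $\phi_i$ on $I_i$ and continue linearly, with slope $\Omega_{ii}$, on both sides. By Lemma~\ref{lem:curv}, all slopes of $\tilde\phi_i$ lie in $[\Omega_{ii}/1000,\ 3000\Lambda\,\Omega_{ii}]$. Therefore the map
\[
x\mapsto\Pi_\Omega\Big(x-\frac1{3000\Lambda}\,\Omega^{-1}\tilde\phi(x)\Big)
\]
contracts the $\Omega$-norm on all of $\R^n$ by a factor $1-1/O(\Lambda)$. Its fixed point $\tilde x$ is the unique point of $v+\cK$ with $\tilde\phi(\tilde x)\in\cK^\perp$. The entries of $\Omega$, $\Omega^{-1}$ and $\tilde\phi(v)$ are $n^{O(1)}$. So $O(\Lambda\log n)$ iterations from $v$, each performed with a sufficiently small error $n^{-O(1)}$, give a point $x'$ within $n^{-4}\xi_r$ of $\tilde x$. If $[x_i'-1,x_i'+1]\subseteq I_i$ for all $i$, return $x'$ together with the values $\sigma_i(x_i')$, computed by bisection. Otherwise fail.

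If the test succeeds, then $\tilde x_i\in I_i$ for all $i$, so $\tilde x$ solves eqn.~\eqref{eq:grad}. The output is accurate because $|\sigma_i'|\le n^3$ on $I_i$. Conversely, let $Z(p)=(x,\sigma)$ satisfy the condition of the lemma. By eqn.~\eqref{eq:deriv}, both $\psi(t)$ and $\psi(\sigma_i(t))$ are $(1/K)$-Lipschitz. Hence $I_i\supseteq[x_i-K/2,x_i+K/2]$. It follows that $\tilde x=x$ and that the test succeeds.
\end{proof}

We can now state the algorithm. Let
\[
\rho=(K/\lambda_0)^{1/r},\qquad\lambda_j=\lambda_0\rho^j,\qquad J=\lceil\rho\ln(1/\xi_r)\rceil,
\]
so that $\lambda_r=K$. The procedure \textsc{Solve}$(j,p,w)$ approximates $z(\lambda_j,p)$ by $J$ proximal steps from $w$, each of which is a problem with weight $\lambda_{j+1}$. The procedure \textsc{Move}$(p)$ approximates $Z(p)$ by following the segment from the last solved parameter $\bar p$ to $p$. We start from
\[
z^\circ=(v,v),\qquad p_0=\psi(z^\circ)+\frac1K\Big(0,\ v-\frac1{4v}\Big),
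\]
which satisfy $Z(p_0)=z^\circ$ and $\|p_0\|\le5$.

\begin{algorithm}[H]
\caption{Long-step IPM}\label{alg:ipm}
\begin{algorithmic}
\State \textbf{Initialize:} pass to the auxiliary LP of Appendix~\ref{app:final}, with its starting point in $\cN(\mu)$.
\While{$4n\mu>2^{-L}$}
\State (a) Compute $D$ and $v$, and run the preprocessing of Algorithm~\ref{alg:solver} on $AD^2A^\ts$.
\State (b) Set $\bar z\gets z^\circ$ and $\bar p\gets p_0$, so that $\Omega=I$. Compute $z\gets\textsc{Solve}(0,0,z^\circ)$.
\State (c) Take the step of Lemma~\ref{lem:step} with $z$ in place of $z^*$, and round it as in Appendix~\ref{app:final}.
\State (d) Set $\mu\gets0.55\mu$.
\EndWhile
\vspace{1mm}
\State \textsc{Solve}$(j,p,w)$:
\State \quad If $j=r$, return \textsc{Move}$(p)$.
\State \quad Otherwise, repeat $J$ times: $w\gets\textsc{Solve}\big(j+1,\ \rho^{-1}p+(1-\rho^{-1})\psi(w),\ w\big)$. Return $w$.
\vspace{1mm}
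\State \textsc{Move}$(p)$:
\State \quad If \textsc{Local}$(p)$ fails, call \textsc{Move}$((\bar p+p)/2)$ and then return \textsc{Move}$(p)$.
\State \quad Otherwise, \emph{accept} its output $u$ and set $\bar p\gets p$.
\State \quad For each $i\le 2n$ with $|\psi(u_i)-\psi(\bar z_i)|>1$, tested with error at most $0.1$, set $\bar z_i\gets u_i$.
\State \quad Update $\Omega$ and return $u$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:phase}
Step (b) returns a point within distance $n^{-20}$ of $z^*$. It calls \textsc{Local} $\Ot(\sqrt n)$ times, always under the hypotheses of Lemma~\ref{lem:local}. In total, it changes an entry of $\Omega$ at most $\Ot(n^{1/2+\delta/2})$ times.
\end{theorem}
\noindent The proof is in Appendix~\ref{app:conv}.

\medskip\noindent\textbf{Running time.}
By Theorem~\ref{thm:phase}, every matrix inverted in eqn.~\eqref{eq:proj} differs from $AD^2A^\ts$ by a matrix of rank $\Ot(n^{1/2+\delta/2})$. We store the corresponding rank-one corrections to the inverse explicitly; Appendix~\ref{app:final} shows that this is stable. Each projection and each update of $\Omega$ then costs $\Ot(\sqrt m\,N+mn^{1/2+\delta/2})$. Since $m\le n\le N$, one pass through the loop costs
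\begin{equation}\label{eq:total}
\Ot\Big(mN+m^{2+\delta}+n^{1/2+\delta/2}\big(\sqrt m\,N+mn^{1/2+\delta/2}\big)\Big)=\Ot\big(n^\delta\sqrt{mn}\,N\big)
\end{equation}
bit operations. There are $O(L)$ passes.

\section{Extensions}\label{sec:ext}

First, for short-and-fat matrices our solver can be applied to a sketched preconditioner of the kind used in~\cite{CLAD20}, in place of $AD^2A^\ts$. We sketch by sampling columns, which preserves sparsity.

\begin{corollary}\label{cor:wide}
If every column of $A$ has at most $\nu\geq1$ non-zeros, the running time in Theorem~\ref{thm:main} can be replaced by
\[
O\Big(n^\delta\big((m+\sqrt n)\,N+m^{3/2}n^{1/2}\nu\big)L^{O(1)}\Big).
\]
For $\nu=O(N/n)$ and $n\le m^2$, this is $O(n^\delta\,mN\,L^{O(1)})$.
\end{corollary}
\begin{proof}
Let $B=AD^2A^\ts$. We use the following standard facts~\cite{SS11}, each of which holds with probability $1-2^{-3L}$. The leverage scores of the columns of $AD$ can be estimated within a factor of two from $O(L)$ solves with $B$ and $O(L)$ products with $A$ and $A^\ts$. Sampling and rescaling $O(mL)$ columns according to these estimates gives a matrix $B'$ with $\frac12B\preccurlyeq B'\preccurlyeq\frac32B$.

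By Theorem~\ref{thm:solver}, constructing $B'$ and preprocessing it cost $\Ot(mN+m^{2+\delta})$. The matrix $B'$ can be applied in time $\Ot(m\nu)$, so each solve with it costs $\Ot(m^{3/2}\nu)$. The Richardson iteration $y\gets y+\frac12B'^{-1}(f-By)$ contracts the $B$-norm of the error by a factor $2/3$. Hence a solve with $B$ costs $\Ot(N+m^{3/2}\nu)$. Substitute this for $\sqrt m\,N$ in eqn.~\eqref{eq:total}.
\end{proof}

Second, Algorithms~\ref{alg:solver} and~\ref{alg:ipm} access $A$ only through products with $A$ and $A^\ts$. So Theorem~\ref{thm:main} holds for any $N\ge n$ such that these products, for vectors with $O(L)$-bit entries, take $\Ot(N)$ bit operations. For example, basis pursuit with a subsampled Hadamard or Toeplitz matrix is solved in $O(n^{3/2+\delta}\sqrt m\,L^{O(1)})$ bit operations, although the matrix is dense.

Third, a minimum cost flow problem with a constant number of commodities on a graph $(V,E)$ is an LP with $O(|E|)$ variables, constraints and non-zeros. It can therefore be solved, in the sense of Theorem~\ref{thm:main}, in $O(|E|^{2+\delta}L^{O(1)})$ bit operations. On sparse graphs this improves the bound $\Ot(|E|^{1/2}|V|^{\omega-1/2})$ of~\cite{BZ23}.

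\section{Conclusions}

We showed that sparse LPs can be solved to high accuracy in almost quadratic time in the bit model, which closes the gap between the known exponents for sparse LPs and for sparse linear systems. The result is theoretical. The hidden constants and the power of $L$ are large, and we have not implemented the algorithm. We leave open whether $\sqrt{mn}$ can be replaced by $m$ for every sparsity pattern, whether the factor $n^\delta$ can be made polylogarithmic, and whether randomness can be avoided.

\appendix

\section{Lattice Reduction}\label{app:lattice}

Here we prove Lemma~\ref{lem:cvp}. For a non-singular matrix $X$, let $\pi_i(X)$ be the natural logarithm of the distance from its $i$-th column to the span of the earlier columns. We call $\pi(X)$ the \emph{profile} of $X$, and we set
\[
\drop(X)=\max_{i\le j}\big(\pi_i(X)-\pi_j(X)\big).
\]
Our goal is a basis with small drop. For two vectors of equal length, write $\pi'\prec_\varepsilon\pi$ if
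\[
\sum_ie^{\lambda\pi_i'}\le e^{|\lambda|\varepsilon}\sum_ie^{\lambda\pi_i}\qquad\text{for all }\lambda\in\R.
\]
The errors $\varepsilon$ add when such relations are composed. Letting $\lambda\to\pm\infty$ shows that the range of $\pi'$ exceeds that of $\pi$ by at most $\varepsilon$ on each side.

\medskip\noindent\textbf{Normalization.}
Let $X$ be dyadic with $O(\beta)$-bit entries and $\|X^{-1}\|\le2^{O(\beta)}$. By (F2), with $O(\beta)$ bits of precision we obtain a dyadic upper triangular matrix $\Theta X$ with positive diagonal, where the singular values of $\Theta$ lie in $[e^{-\varepsilon_0},e^{\varepsilon_0}]$. Here $\varepsilon_0=2^{-C\beta}$, for a constant $C$ of our choice. This changes each entry of the profile by at most $\varepsilon_0$. We then make the matrix size-reduced by subtracting integer multiples of earlier columns from later ones, which leaves the profile unchanged. The multipliers have $O(\beta)$ bits, because the matrix and its inverse have norm $2^{O(\beta)}$. We call these two operations a \emph{normalization}. It takes $O(d^3)$ operations on $O(\beta)$-bit numbers.

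\medskip\noindent\textbf{The recursion.}
The procedure $\textsc{Reduce}_j$ takes a size-reduced dyadic matrix $R$ of dimension $d_j=2g^j$ and returns a unimodular matrix $U$. For $j=0$ it applies (F1). For $j\ge1$, it splits the indices into $q=2g$ consecutive blocks of equal size, numbered $1,\dots,q$. We add empty blocks $0$ and $q+1$, and we let \emph{window} $a$ consist of blocks $a$ and $a+1$, for $0\le a\le q$. Round $t=1,2,\dots$ does the following.
\begin{enumerate}
\item For each $a\equiv t\pmod2$ with $1\le a\le q-1$, call $\textsc{Reduce}_{j-1}$ on the diagonal submatrix of window $a$.
\item Multiply the current matrix on the right by the block diagonal matrix formed by the results, with the identity on unprocessed blocks. Then normalize.
\end{enumerate}
The procedure runs for an odd number $O(q^2\log^2\beta)$ of rounds, and returns the product of all the unimodular transformations it applied.

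\begin{lemma}\label{lem:reduce}
Run $\textsc{Reduce}_r$ on the matrix of Lemma~\ref{lem:cvp}. All numbers have $O(\beta)$ bits. Every call to $\textsc{Reduce}_j$, with input $R$ and output $U$, satisfies $\drop(RU)\le\Delta_j$, where $\Delta_0=1$ and $\Delta_j=48q(\Delta_{j-1}+1)\ln d$.
\end{lemma}
\begin{proof}
\emph{Profiles and precision.} The whole recursion performs $\beta^{O(1)}$ normalizations. We choose $C$ so that their errors sum to at most $\varepsilon=1/(2d)$. We claim that each call satisfies $\pi(RU)\prec_{\varepsilon'}\pi(R)$, where $\varepsilon'$ is at most twice the total error of the normalizations inside it.

For $j=0$, a shortest vector has length between $\min\{R_{11},R_{22}\}$ and $R_{11}$, and the sum of the profile is invariant. So the new profile is an average of the old one and its reversal, and the claim follows by convexity. The drop is at most $\ln(2/\sqrt3)\le1$. For $j\ge1$, the matrix formed in a round is block upper triangular before normalization. Its profile is therefore the concatenation of the profiles of its diagonal blocks. The claim follows by induction, since the final matrix is $\Theta RU$ with $\Theta$ a product of the factors from the normalizations.

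In particular, all profiles stay in $[-1,\beta+1]$. A size-reduced matrix is a diagonal matrix times a unit triangular matrix with entries at most $1$. As $d\le\beta$, all our size-reduced matrices and their inverses have norm $2^{O(\beta)}$. Every accumulated transformation has the form $R^{-1}\Theta^{-1}R'$ for two such matrices, so it and its inverse have $O(\beta)$-bit entries. These bounds depend neither on the round nor on the precision. This justifies all the normalizations.

\emph{A potential function.} Let $j\ge1$ and $\Delta'=\Delta_{j-1}+1$. By induction, after each round the profile of every processed window has drop at most $\Delta'$. Fix $0<\lambda\le1/(8q\Delta')$. After round $t$, let $P_a$ and $Q_a$ be the sums of $e^{\lambda\pi_i}$ and of $e^{-\lambda\pi_i}$ over block $a$. Let $X_a=P_a+P_{a+1}$ and $Y_a=Q_a+Q_{a+1}$ be the corresponding masses of window $a$. Put $w(h)=h(2q-h)$ for $h\ge0$ and $w(h)=0$ for $h<0$, and define
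\[
\Phi_t=\sum_{a\equiv a'\equiv t\ (\mathrm{mod}\ 2)}w\Big(\frac{a'-a}2\Big)X_aY_{a'}.
\]
We show that
\begin{equation}\label{eq:potential}
\Phi_{t+1}\le\Big(1-\frac1{4q^2}\Big)\Phi_t+3d^2.
\end{equation}
Regroup the blocks into the windows of round $t+1$. The left block of window $a$ joins window $a-1$, and its right block joins window $a+1$.

Consider a pair $a<a'$ and let $h=(a'-a)/2\ge1$. We have $P_a\le e^{\lambda\Delta'}P_{a+1}$ and $Q_{a'+1}\le e^{\lambda\Delta'}Q_{a'}$; this is trivial when $a=0$ or $a'=q$, respectively. So a fraction at least $1/(1+e^{\lambda\Delta'})\ge\frac12-\frac1{32q}$ of $X_a$ moves right, and at least the same fraction of $Y_{a'}$ moves left. The new weight of the product $X_aY_{a'}$ is $\Ex\,w(h+\zeta)$, where $\zeta=1-I-I'$ and $I,I'$ are independent Bernoulli variables whose means are these fractions. As $w$ increases on $[0,q]$, the worst case is that both means equal $\frac12-\frac1{32q}$. Then $\Ex\,\zeta=1/(16q)$ and $\Ex\,\zeta^2\ge1/2$, so
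\[
\Ex\,w(h+\zeta)=w(h)+(2q-2h)\,\Ex\,\zeta-\Ex\,\zeta^2\le w(h)-\frac38\le\Big(1-\frac3{8q^2}\Big)w(h).
\]
A pair with $a=a'$ contributes $w(1)P_aQ_{a+1}\le2q\cdot2(d/q)^2$, and at most $q/2$ of these terms are non-zero. Together they contribute at most $2d^2$. A pair with $a>a'$ contributes nothing.

Finally, by the first part of the proof, round $t+1$ multiplies each mass of each of its windows by at most $e^{2\lambda\varepsilon}$. Increasing $C$ so that $\varepsilon\le1/(4d)$, the products grow by a factor of at most $e^{4\lambda\varepsilon}\le e^{1/(8q^2)}$. This proves eqn.~\eqref{eq:potential}.

\emph{Convergence.} Suppose that the drop is $\Delta>0$ after some odd round. Take $\lambda=\min\{1/(8q\Delta'),\,12\ln d/\Delta\}$. The potential is then at most $q^2d^2e^{\lambda\Delta}\le d^{16}$. By eqn.~\eqref{eq:potential}, it is at most $13q^2d^2\le d^6$ after $O(q^2\log d)$ further rounds. After an odd round, every index lies in a processed window. Two indices $i<i'$ then either share a window or satisfy $e^{\lambda(\pi_i-\pi_{i'})}\le\Phi_t$. So the drop has become at most
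\[
\max\Big\{\Delta',\ \frac{\ln(13q^2d^2)}\lambda\Big\}\le\max\Big\{\Delta_j-1,\ \frac\Delta2\Big\},
\]
where we used $13q^2d^2\le\frac{13}{16}d^6$. The initial drop is $O(\beta)$, so $O(\log\beta)$ such stages bring it to at most $\Delta_j-1$. Removing the factor $\Theta$ adds at most $1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cvp}]
A call to $\textsc{Reduce}_j$ makes $O(g^3\log^2\beta)$ recursive calls and $O(g^2d_j^3\log^2\beta)$ arithmetic operations of its own. Since $d_j=gd_{j-1}$ and $r$ is constant, each level of the recursion costs $g^2d^3\beta\,\mathrm{polylog}(\beta)$ bit operations. We store $U$, the final size-reduced matrix $R'=\Theta RU$, and $U^{-1}$. The last is found by Gaussian elimination modulo a power of two with $O(\beta)$ bits. By the proof of Lemma~\ref{lem:reduce}, $\drop(R')\le\Delta_r=O(d\log^rd)$, and $\Theta$ has condition number at most $2$.

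Given $\xi$, we use Babai's rounding~\cite{Bab86}. Back substitution finds $u\in\Z^d$ such that $y=R'(U^{-1}\xi+u)$ has $|y_i|\le R'_{ii}/2$ for all $i$. We return $R(\xi+Uu)=\Theta^{-1}y$. This takes $O(d^2)$ operations on $O(\beta)$-bit numbers. Let $y'=R'(U^{-1}\xi+u')$ with $u'\ne u$, and let $j$ be the last index at which $u$ and $u'$ differ. Then $y_i=y_i'$ for $i>j$, and $|y_j'|\ge R'_{jj}/2$. For $i\le j$ we have $|y_i|\le e^{\Delta_r}R'_{jj}/2$. Hence $\|y\|^2\le(1+de^{2\Delta_r})\|y'\|^2$, and we can take $\gamma=2(1+de^{2\Delta_r})^{1/2}$.
\end{proof}

\section{Convergence analysis of Algorithm~\ref{alg:ipm}}\label{app:conv}

\subsection{Additional notation}

Let $\cD(a,b)=h(a)-h(b)-\psi(b)^\ts(a-b)$ be the Bregman divergence of $h$. It satisfies the three-point identity
\begin{equation}\label{eq:three}
\cD(a,c)=\cD(a,b)+\cD(b,c)+\big(\psi(b)-\psi(c)\big)^\ts(a-b).
\end{equation}
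Let $\chi(t)=\int_0^t\sqrt{\psi'}$, and define the metric $H(a,b)=\|\chi(a)-\chi(b)\|$. Since $\psi'\le1/K$, all real $t,t'$ satisfy
\begin{equation}\label{eq:chi}
|\chi(t)-\chi(t')|\ge\sqrt K\,|\psi(t)-\psi(t')|.
\end{equation}

\begin{lemma}\label{lem:compare}
Let $a,b\in\R^{2n}$ and $q(a,b)=\sum_i(a_i-b_i)^2/(K+|a_i|+|b_i|)$.
\begin{enumerate}
\item[(i)] $q(a,b)\le2\cD(a,b)$, and $q(a,b)\le H^2(a,b)\le(\psi(a)-\psi(b))^\ts(a-b)=\cD(a,b)+\cD(b,a)$.
\item[(ii)] If $\cD(a,b)\le t$ or $\cD(b,a)\le t$, then
\[
\|a\|_\infty=O(\|b\|_\infty+K+t)\quad\text{and}\quad\|a-b\|^2\le2t\,(K+\|a\|_\infty+\|b\|_\infty).
\]
\item[(iii)] If $\|a\|_\infty,\|b\|_\infty\le n^3$, then $\cD(a,b)\le8\Lambda H^2(a,b)$ and $H^2(a,b)\le16\Lambda\,\cD(a,b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) and (iii) it suffices to treat scalars. Let $S=K+|a|+|b|$. Between $a$ and $b$ we have $\psi'\ge1/S$. This gives the two bounds on $q$ in (i), and the bound on $H^2$ is the Cauchy--Schwarz inequality. Part (ii) follows from $q(a,b)\le2t$.

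By (i), part (iii) follows from $(\psi(a)-\psi(b))(a-b)\le8\Lambda\,q(a,b)$, which we now prove. If $|a-b|\le S/4$, every $t$ between $a$ and $b$ has $K+|t|\ge S/4$, so $\psi'(t)\le6/S$. Otherwise, the left-hand side is at most $2\Lambda|a-b|\le8\Lambda(a-b)^2/S$.
\end{proof}

\subsection{Number of local solves and number of updates}

We first analyze \textsc{Move}. Define $E(p,p')=(p-p')^\ts(Z(p)-Z(p'))$. The monotonicity of $\cT$ and Lemma~\ref{lem:compare}(i) give
\begin{equation}\label{eq:E}
E(p,p')\ge\big(\psi(Z(p))-\psi(Z(p'))\big)^\ts\big(Z(p)-Z(p')\big)\ge H^2\big(Z(p),Z(p')\big).
\end{equation}
The \emph{energy} of a call \textsc{Move}$(p)$ is $E(\bar p,p)$, evaluated when the call begins. We regard $z^\circ$ as the first accepted point. The state of the algorithm is \emph{valid} if the last accepted point is within $\xi_r$ of $Z(\bar p)$ and $\|\bar z\|_\infty\le n^{5/2}$. The initial state is valid.

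\begin{lemma}\label{lem:move}
Let \textsc{Move}$(p)$ be called in a valid state, with energy $E$. Assume that $\|p\|_\infty,\|\bar p\|_\infty\le\Lambda$ and that $\|Z(p)\|_\infty,\|Z(\bar p)\|_\infty=O(n\Lambda)$. Then the call returns a point within $\xi_r$ of $Z(p)$ and keeps the state valid. Its recursion has depth $O(\log n)$ and contains at most $1+16E/K$ calls, whose energies sum to at most $2E$.
\end{lemma}
\begin{proof}
By assumption, $E=O(n^2\Lambda^2)$. By eqn.~\eqref{eq:E}, the quantity $(p-\bar p)^\ts Z(p')$ is non-decreasing as $p'$ moves along the segment from $\bar p$ to $p$. So $\cD(Z(p'),Z(\bar p))\le E(\bar p,p')\le E$ on this segment, and Lemma~\ref{lem:compare}(ii) gives $\|Z(p')\|_\infty=O(n^2\Lambda^2)$. Hence the state stays valid, and Lemma~\ref{lem:local} applies throughout.

The last accepted point $u$ always satisfies $\|\psi(u)-\psi(\bar z)\|_\infty\le1.1$. In a call with energy at most $K/4$, eqns.~\eqref{eq:chi} and~\eqref{eq:E} show that each entry of $\psi(Z(\cdot))$ changes by at most $1/2$. So \textsc{Local} does not fail in such a call. If a call does split, the energies of its two halves sum to exactly half of its own. The bounds on the depth and on the total energy follow. At most $8E/K$ calls split, which bounds the number of calls.
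\end{proof}

For a call \textsc{Solve}$(j,p,w)$, we say that $j$ is its \emph{level}, $w$ is its \emph{start}, and $z(\lambda_j,p)$ is its \emph{target}.

\begin{lemma}\label{lem:solve}
In Step (b), every call of level $j$ returns a point within $\xi_j$ of its target. All starts and targets have $\ell_\infty$ norm $O(n\Lambda)$. The sum of $\cD(\text{target},\text{start})$ over all calls to \textsc{Solve} is $O(n\Lambda)$.
\end{lemma}
\begin{proof}
We have $\cD(z^*,0)=h(z^*)\le5n\Lambda$. Lemmas~\ref{lem:step} and~\ref{lem:compare}(ii) give $\|z^*\|\le8n\sqrt\Lambda$. Since $\|\psi(z^\circ)\|\le3$,
\[
\cD(z^*,z^\circ)\le h(z^*)+3\|z^*-z^\circ\|\le6n\Lambda.
\]
We prove by induction, in the order of execution, that a call of level $j$ with target $z$ and start $w$ begins with $\cD(z,w)\le6n\Lambda+j$ and $\|w\|_\infty,\|z\|_\infty\le C_jn\Lambda$, and ends within $\xi_j$ of $z$. Here $C_0,\dots,C_r$ are constants. The parameter $p$ of a call is a convex combination of $0$ and of the values of $\psi$ at starts, so $\|p\|_\infty\le\Lambda$. At level $r$, the accuracy of the output therefore follows from Lemma~\ref{lem:move}.

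Let $j<r$. Let $w_i$ and $z_i$ be the start and the target of the $i$-th child, and let $w_{i+1}$ be its output. The target $z_i$ solves
\[
0\in\cT(z_i)+\lambda_j\big(\psi(z_i)-p\big)+(\rho-1)\lambda_j\big(\psi(z_i)-\psi(w_i)\big).
\]
Comparing this with eqn.~\eqref{eq:reg} for $z$, and using monotonicity, we get
\[
(\rho-1)\big(\psi(z_i)-\psi(w_i)\big)^\ts(z-z_i)\ge\big(\psi(z)-\psi(z_i)\big)^\ts(z-z_i)\ge\cD(z,z_i).
\]
By eqn.~\eqref{eq:three}, this is the same as
\begin{equation}\label{eq:prox}
\cD(z,z_i)\le(1-\rho^{-1})\big(\cD(z,w_i)-\cD(z_i,w_i)\big).
\end{equation}
Suppose that $\cD(z,w_i)\le6n\Lambda+j+1$, as is true for $i=1$. Then $\cD(z,z_i)$ and $\cD(z_i,w_i)$ obey the same bound. By Lemma~\ref{lem:compare}(ii), applied with $z$, we get $\|w_i\|_\infty,\|z_i\|_\infty\le C_{j+1}n\Lambda$ for a constant $C_{j+1}$ that does not depend on $i$. So the child begins as claimed, and $\|w_{i+1}-z_i\|\le\xi_{j+1}$. The gradient of $\cD(z,\cdot)$ at a point $u$ has entries $\psi'(u_l)(u_l-z_l)$, so its norm near $z_i$ is at most $n^2$. Hence
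\begin{equation}\label{eq:prox2}
\cD(z,w_{i+1})\le(1-\rho^{-1})\big(\cD(z,w_i)-\cD(z_i,w_i)\big)+n^2\xi_{j+1}.
\end{equation}
As $Jn^2\xi_{j+1}\le1$, our supposition holds for all $i\le J+1$. Iterating eqn.~\eqref{eq:prox2} gives
\[
\cD(z,w_{J+1})\le7n\Lambda e^{-J/\rho}+\rho n^2\xi_{j+1}\le n^3\xi_{j+1}.
\]
By Lemma~\ref{lem:compare}(ii), $\|z-w_{J+1}\|^2\le n^5\xi_j^3\le\xi_j^2$. This completes the induction.

Summing eqn.~\eqref{eq:prox2} over $i$ gives $\sum_i\cD(z_i,w_i)\le\cD(z,w)+1$. There are $O(J^r)=\Ot(\sqrt n)$ calls in total, so the sum over each of the $r+1$ levels is at most $7n\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
The accuracy follows from Lemma~\ref{lem:solve}. The start of every call to \textsc{Solve} is the last point accepted before it, and its output is the last point accepted during it. For a call to \textsc{Solve} or \textsc{Move}, define its \emph{displacement} as the squared $H$-distance between these two accepted points. By Lemmas~\ref{lem:compare}(iii) and~\ref{lem:solve}, the displacements of all calls to \textsc{Solve} sum to $O(n\Lambda^2)$.

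\emph{Bounding the energy.} Let $p_l$ and $u_l$ be the parameter and the output of the $l$-th call of level $r$, for $l=1,\dots,J^r$. Unwinding the recursion gives
\[
p_l=\sum_{j=1}^r\theta_j\,\psi(w_{l,j}),\qquad\theta_j=(1-\rho^{-1})\rho^{j-r},
\]
where $w_{l,j}$ is the start of the call of level $j$ that contains the $l$-th call of level $r$. Note that $\sum_j\theta_j\le1$. Let $\mathcal J_l$ be the set of levels $j\ge1$ whose call ends with the output $u_l$. Then $w_{l+1,j}=u_l$ for $j\in\mathcal J_l$, and $w_{l+1,j}=w_{l,j}$ otherwise. By eqn.~\eqref{eq:three} and Lemma~\ref{lem:compare}(iii),
\begin{align*}
E(p_l,p_{l+1})&\le1+\sum_{j\in\mathcal J_l}\theta_j\big(\psi(u_l)-\psi(w_{l,j})\big)^\ts(u_{l+1}-u_l)\\
&\le1+\sum_{j\in\mathcal J_l}\theta_j\,\cD(u_{l+1},w_{l,j})\\
&\le1+16\Lambda H^2(u_{l+1},u_l)+16\Lambda\sum_{j\in\mathcal J_l}H^2(u_l,w_{l,j}).
\end{align*}
The additive $1$ covers the errors $\|u_l-Z(p_l)\|\le\xi_r$. Each term $H^2$ is the displacement of a call to \textsc{Solve}, and each call appears at most twice as $l$ varies. For the first call, $\|p_1-p_0\|=O(1)$, and $\|Z(p_1)-z^\circ\|=O(n\Lambda)$ by Lemma~\ref{lem:compare}(ii). Altogether,
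\[
\sum_{l\ge0}E(p_l,p_{l+1})=O(n\Lambda^3).
\]
By Lemma~\ref{lem:move}, \textsc{Local} is called $J^r+O(n\Lambda^3/K)=\Ot(\sqrt n)$ times. By the same lemma and eqn.~\eqref{eq:E}, the displacements of all calls, to either procedure, sum to $O(n\Lambda^3)$.

\emph{Bounding the updates.} Let $a_0=z^\circ,a_1,a_2,\dots$ be the accepted points. The calls form an ordered tree whose leaves correspond to $a_1,a_2,\dots$. It has $r$ levels of degree $J$, followed by $O(\log n)$ levels of degree at most two. So every interval of leaves is the disjoint union of the leaf sets of at most $J'=O(J+\log n)$ calls.

Suppose that $\bar z_i$ is set at time $t$, possibly $t=0$, and is next changed at time $t'$. Then the $i$-th entries of $\psi(a_t)$ and $\psi(a_{t'})$ differ by at least $0.9$. By eqn.~\eqref{eq:chi}, those of $\chi(a_t)$ and $\chi(a_{t'})$ differ by at least $0.9\sqrt K$. Split $(t,t']$ into at most $J'$ calls. By the Cauchy--Schwarz inequality, coordinate $i$ contributes at least $0.8K/J'$ to the sum of their displacements. Different changes of $\bar z_i$ give disjoint intervals, and hence different calls. Summing over $i$, the total number of changes is
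\[
O(J'n\Lambda^3/K)=\Ot(\rho\sqrt n)=\Ot(n^{1/2+\delta/2}).\qedhere
\]
\end{proof}

\subsection{Initialization, precision, and proof of Theorem~\ref{thm:main}}\label{app:final}

\noindent\textbf{The auxiliary LP.}
Let $R=2^L$ and $U=2^{6L}$. We run the IPM on
\begin{align*}
\min\ c^\ts x+U\one^\ts(u+u'),\quad\text{subject to }\ &Ax+u-u'=b,\\
&\one^\ts x+x_0=(n+1)R,\qquad x,x_0,u,u'\ge0.
\end{align*}
Start from $x=R\one$ and $x_0=R$, and let $u$ and $u'$ be $RU\one\pm\frac12(b-RA\one)$. Let the dual variable of the last constraint be $-U^2$, and let the other dual variables be zero. The dual slacks are $c+U^2\one$ for $x$, $U^2$ for $x_0$, and $U\one$ for $u$ and $u'$. All complementary products lie in $[\frac12RU^2,\frac32RU^2]$. So this point is in $\cN(\mu_0)$ with $\mu_0=\frac12RU^2$.

The solution $x^*$ extends to a feasible point with $u=u'=0$. Therefore, once the duality gap is at most $2^{-L}$,
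\[
c^\ts x+U\|Ax-b\|_1\le c^\ts x^*+2^{-L}.
\]
As $|c^\ts x|,|c^\ts x^*|\le2^{3L}$, both guarantees of Theorem~\ref{thm:main} follow.

From now on, $A,b,c,m,n,N$ refer to the auxiliary LP, as they do in Section~\ref{sec:ipm}. The sizes have grown by constant factors, and $A$ now contains the identity as a submatrix. Let $(x^0,s^0)$ be the starting point. Every iterate satisfies $(x-x^0)^\ts(s-s^0)=0$, and so $x^\ts s^0+s^\ts x^0\le8n\mu_0$. Together with $x_is_i\ge\mu\ge2^{-O(L)}$, this shows that all $x_i$, $s_i$ and $D_{ii}$ lie between $2^{-O(L)}$ and $2^{O(L)}$, uniformly over the run. The entries of $\Omega$ lie in $[n^{-3},n^3]$. Hence every matrix $AD^2\Omega^{-1}A^\ts$, and its inverse, has norm at most some $\kappa=2^{O(L)}$.

It follows that eqn.~\eqref{eq:proj} can be evaluated to any accuracy $2^{-O(L)}$ by rounding $D^2\Omega^{-1}$ to $O(L)$ bits and solving one system to accuracy $2^{-O(L)}$. Let $B_0,B_1,\dots$ be the rounded matrices that occur during one pass, where consecutive matrices differ in one entry of $\Omega$. By Theorem~\ref{thm:phase}, there are fewer than $n$ of them. In Step (a) we scale $B_0$ to an integer matrix and apply Theorem~\ref{thm:solver} with a sufficiently large multiple of $L$.

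\begin{lemma}\label{lem:woodbury}
If the preprocessing succeeds, then solving a system with $B_t$ to accuracy $2^{-O(L)}$, and passing from $B_t$ to $B_{t+1}$, each take $\Ot(\sqrt m\,N+mt)$ bit operations.
\end{lemma}
\begin{proof}
We have $B_{t+1}=B_t+\alpha aa^\ts$ for a column $a$ of $A$. With $z=B_t^{-1}a$, the Sherman--Morrison formula reads
\[
B_{t+1}^{-1}=B_t^{-1}-\frac{\alpha}{1+\alpha a^\ts z}\,zz^\ts .
\]
We store each rank-one term in factored form, with $O(L)$ bits per entry and with error at most $\varepsilon=1/(\kappa n^2)$ in norm. Given $f$, we scale it, round it, and query Algorithm~\ref{alg:solver}. Subtracting the $t$ stored terms applied to $f$, we obtain a vector $y$ with $\|y-B_t^{-1}f\|\le(t+2)\varepsilon\|f\|$. Thus $\|f-B_ty\|\le\|f\|/2$. Repeating this $O(L)$ times on the residual solves the system to any accuracy $2^{-O(L)}$, in the stated time.

The denominator $1+\alpha a^\ts z$ is an eigenvalue of $B_t^{-1}B_{t+1}$, so it is at least $\kappa^{-2}$. One accurate solve for $z$ therefore gives the new term with error at most $\varepsilon$, whatever the errors of the earlier terms were.
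\end{proof}

\noindent\textbf{Rounding in Step (c).}
The output of Step (b) gives the scaled vectors $x^+$ and $s^+$ of Lemma~\ref{lem:step} with error $O(n^{-20})$. We project them orthogonally onto $v+\cK$ and $v+\cK^\perp$, which does not increase the error. This takes two solves with $AD^2A^\ts$, and the second one also gives the dual vector $y$. We perform these solves to accuracy $2^{-CL}$ for a large constant $C$, undo the scaling, and round $x$ and $y$ to multiples of $2^{-CL}$. We then set $s=c-A^\ts y$, and adjust the variables of the identity submatrix so that $Ax=b$ holds exactly. In scaled coordinates, the result is within $n^{-10}$ of $(x^+,s^+)$. The entries of $x^+$ and $s^+$ are $O(n)$, and the bounds of Lemma~\ref{lem:step} have slack, since $0.555>0.55$ and $2.15<4\cdot0.55$. So the new point lies in $\cN(0.55\mu)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\mu_0=2^{O(L)}$, the loop ends after $O(L)$ passes, with duality gap at most $4n\mu\le2^{-L}$. As shown above, the output then satisfies both guarantees. Randomness is used only in Step (a), where each pass fails with probability at most $2^{-3L}$. The guarantee of Theorem~\ref{thm:solver} holds for all right-hand sides at once, so it applies to our adaptively chosen queries. A union bound gives success probability at least $1-2^{-L}$. We stop the algorithm if it exceeds its time bound.

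By Theorems~\ref{thm:solver} and~\ref{thm:phase} and Lemmas~\ref{lem:local} and~\ref{lem:woodbury}, the cost of each pass is given by eqn.~\eqref{eq:total}. The power of $\log(nL)$ hidden there is $O(n^\delta L)$. Replacing $\delta$ by $\delta/2$ concludes the proof.
\end{proof}

\end{document}
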